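\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{center}
\Large\bf Quantum Hypothesis Testing:\\ Refinements to Large-Sample Asymptotics
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Testing between two quantum states from $n$ copies is the basic problem of quantum statistics, and the exponential decay rates of its errors are known. In this paper we find the factors in front of the exponentials. Using mod-$\phi$ convergence, we prove a quantum Bahadur--Rao theorem. It gives the exact constants in the quantum Chernoff and Hoeffding bounds, and an expansion of the optimal weighted error to all orders. Non-commutativity enters through a single function, $\pi z(1-z)/\sin\pi z$, which does not depend on the states. We also show that the third-order term in quantum Stein's lemma is $\frac12\log n$, and that for non-commuting states the strong converse prefactor has exact order $n^{-1/2}$, which differs from the classical order.
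\end{abstract}

\section{Introduction}

In quantum hypothesis testing one receives $n$ copies of a system prepared in one of two states $\rho$ and $\sigma$, and must identify the state by a joint measurement. The optimal tests have long been known \cite{Helstrom}: they are spectral projections of $\rho^{\otimes n}-e^t\sigma^{\otimes n}$. Their error probabilities underlie much of quantum information theory. When $\rho$ and $\sigma$ commute, the problem is the classical one of Neyman and Pearson.

The exponential rates of these errors are given by quantum Stein's lemma \cite{HP,ON}, the quantum Chernoff bound \cite{A07,NS}, the quantum Hoeffding bound \cite{Hayashi,Nagaoka} and the strong converse exponent \cite{MO}. These results are of logarithmic type. Classically much more is known. The theorem of Bahadur and Rao \cite{BR} gives the errors up to a factor $1+o(1)$, and Strassen \cite{Strassen} found the term $\frac12\log n$ in Stein's lemma.

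In this paper we prove quantum counterparts of these refinements. Theorem~\ref{thm:main} and Corollary~\ref{cor} give exact asymptotics in the Chernoff and Hoeffding regimes, on any separable Hilbert space. In finite dimensions, Theorem~\ref{thm:stein} identifies the third-order term in Stein's lemma, which was left open in \cite{Li,TH}, and Theorem~\ref{thm:sc} determines the power of $n$ in the strong converse regime.

The difficulty is that the spectrum of $\rho^{\otimes n}-e^t\sigma^{\otimes n}$ has no product structure, so the errors are not tail probabilities of a sum of independent variables. Earlier work compares the problem with a classical one and loses a factor in doing so. The finite-sample bounds of \cite{AMV} differ by powers of $n$. Cheng, Hsieh and Tomamichel \cite{CHT} obtained sharper lower bounds by applying Bahadur--Rao estimates to the classical distributions of Nussbaum and Szko\l a \cite{NS}. The closest work we know is that of Cheng and Liu \cite{CL}, who bound the optimal error within a factor of two by a harmonic-mean quantity, and so obtain the Chernoff asymptotics up to a constant factor.\footnote{We quote \cite{CL} from memory. None of our proofs depends on it.} To our knowledge, the exact constants, the expansions, and Theorems~\ref{thm:stein} and \ref{thm:sc} are new.

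Our formulation follows the work of Gao and Zhu \cite{GZ} on affine point processes, which builds on the mod-$\phi$ theory of \cite{FMN}. Their idea is to show that a Laplace transform with no product structure, once divided by that of an i.i.d.\ sum, converges \emph{exponentially fast} to a limiting function. Tilting, smoothing and Laplace's method then expand tail expectations to every order. We cast the proof of Theorem~\ref{thm:main} in this form, in two steps.

First, we give a version of their expansion that applies to discrete reference measures (Proposition~\ref{prop:exp}). Second, we write the optimal quantum error as a tail expectation of a measure $\mu_n$ on the real line, and prove that $\mu_n$ converges mod-$\phi$ exponentially fast (Theorem~\ref{thm:mod}). The second step is the main one. It rests on a Fredholm determinant formula for the error, in which all terms but the first are controlled by a dimension-free trace inequality. Theorems~\ref{thm:stein} and \ref{thm:sc} lie outside the strip of convergence. For them we apply tilting and smoothing directly to operators.

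The limiting function measures the effect of non-commutativity. It equals $1$ if the states commute, and $\pi z(1-z)/\sin\pi z$ otherwise, however small the commutator is. So the Nussbaum--Szko\l a distributions, which give the right Chernoff and Hoeffding exponents, do not give the right constants.

Section~\ref{sec:model} sets up the problem and recalls known results. Section~\ref{sec:main} states ours. Section~\ref{sec:mod} contains the general expansion. Section~\ref{sec:proofs} proves the mod-$\phi$ convergence and the main results, and Section~\ref{sec:ex} gives examples. The remaining proofs and the standard facts we use are in the Appendix.

\section{Quantum hypothesis testing and existing results}\label{sec:model}

A state is a positive operator of trace one on a separable Hilbert space, and a test is an operator $0\le T\le1$. We write $\|\cdot\|_p$ for Schatten norms, and $s_k(\cdot)$, $\lambda_k(\cdot)$ for singular values and eigenvalues in decreasing order. The letters $c,C$ denote positive constants independent of $n$, and $a_n\asymp b_n$ means $cb_n\le a_n\le Cb_n$ for all large $n$.

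For positive trace-class operators $A,B$, let
\begin{equation}\label{eq:E}
\cE(A,B)=\min_T\{\tr A(1-T)+\tr BT\}=\tr A-\tr(A-B)_+=\tfrac12(\tr A+\tr B-\|A-B\|_1).
\end{equation}
The minimum is attained at a projection \cite{Helstrom}. Put $E_n(t)=\cE(\rho^{\otimes n},e^t\sigma^{\otimes n})$. With priors $\pi_0,\pi_1>0$ on $\rho,\sigma$, the least probability of error is $P_n=\pi_0E_n(\log(\pi_1/\pi_0))$. The two asymmetric problems are
\begin{align}
\varepsilon_n(r)&=\min\{\tr\rho^{\otimes n}(1-T):\tr\sigma^{\otimes n}T\le e^{-nr}\}=\sup_t\{E_n(t)-e^{t-nr}\},\label{eq:dual1}\\
\beta_n(\varepsilon)&=\min\{\tr\sigma^{\otimes n}T:\tr\rho^{\otimes n}(1-T)\le\varepsilon\}=\sup_t e^{-t}(E_n(t)-\varepsilon).\label{eq:dual2}
\end{align}
The second equalities are Lagrange duality for the compact convex set of achievable error pairs.

Let $p_i,q_j$ be the nonzero eigenvalues of $\rho,\sigma$, with orthonormal eigenvectors $e_i,f_j$. Following \cite{NS}, define
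\[
\phi=\sum_{i,j}q_j|\langle e_i,f_j\rangle|^2\,\delta_{\log(p_i/q_j)},\qquad
Q(z)=\int e^{zx}\phi(dx)=\tr\rho^z\sigma^{1-z},\quad 0<\re z<1.
\]
We call $\phi$ lattice if it is carried by a set $x_0+b\Z$, and then take $b$ maximal. Set
\[
\eta(\alpha)=\begin{cases}\log Q(\alpha),&0<\alpha<1,\\[2pt]
\log\tr\big(\sigma^{\frac{1-\alpha}{2\alpha}}\rho\,\sigma^{\frac{1-\alpha}{2\alpha}}\big)^\alpha,&\alpha>1,\end{cases}
\qquad
\begin{aligned}r(\alpha)&=\alpha\eta'(\alpha)-\eta(\alpha),\\ I(\alpha)&=(\alpha-1)\eta'(\alpha)-\eta(\alpha).\end{aligned}
\]
We use $\alpha>1$ only in finite dimensions with $\sigma>0$. In that setting $e^x\phi(dx)$ is a probability measure with mean $D=\tr\rho(\log\rho-\log\sigma)$, and we denote its variance by $V$.

We shall refine the following two results.

\begin{theorem}[\cite{A07,NS,Hayashi,Nagaoka,MO}]\label{thm:old1}
Let $\rho\ne\sigma$ be invertible states in finite dimensions. Then $n^{-1}\log P_n\to\min_{0<\alpha<1}\eta(\alpha)$. Moreover $n^{-1}\log\varepsilon_n(r(\alpha))\to-I(\alpha)$ for $0<\alpha<1$, and $n^{-1}\log(1-\varepsilon_n(r(\alpha)))\to-I(\alpha)$ for $\alpha>1$.
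\end{theorem}

\begin{theorem}[\cite{Li,TH}]\label{thm:old2}
In finite dimensions, let $\sigma>0$, $V>0$ and $0<\varepsilon<1$. Then
\[
-\log\beta_n(\varepsilon)=nD+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+O(\log n),
\]
where $\Phi$ is the standard normal distribution function.
\end{theorem}

\section{Main results: refined large-sample asymptotics}\label{sec:main}

Our first result is a Bahadur--Rao theorem for the optimal quantum error. Let $\Lambda(z)=\pi/\sin\pi z$.

\begin{theorem}\label{thm:main}
Let $\rho,\sigma$ be non-commuting states on a separable Hilbert space, and suppose that $\phi$ is not a point mass. For $0<\alpha<1$ and $t=n\eta'(\alpha)$, write
\[
E_n(t)=\frac{e^{-nI(\alpha)}}{\sqrt{2\pi n\eta''(\alpha)}}\,\mathcal C_n(\alpha).
\]
The following hold as $n\to\infty$, uniformly for $\alpha$ in any compact set $\cK\subset(0,1)$.
\begin{itemize}
\item[(1)] If $\phi$ is non-lattice, then $\mathcal C_n(\alpha)\to\Lambda(\alpha)$. Suppose also that
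\begin{equation}\label{eq:dio}
\inf_{\alpha\in\cK,\,|\xi|\ge1}e^{\epsilon|\xi|}\Big(1-\frac{|Q(\alpha+i\xi)|}{Q(\alpha)}\Big)>0\qquad\text{for every }\epsilon>0.
\end{equation}
Then for every $m\ge0$,
\begin{equation}\label{eq:series}
\mathcal C_n(\alpha)=\sum_{k=0}^m\frac{c_k}{n^k}+O(n^{-m-1}),
\end{equation}
where $c_0=\Lambda(\alpha)$ and $c_k$ is given by \eqref{eq:ck}.
\item[(2)] If $\phi$ is lattice, then \eqref{eq:series} holds with $\Lambda$ replaced, in every coefficient, by
\[
\Lambda_y(z)=\sum_{j\in\Z}\Lambda(z+2\pi ij/b)\,e^{-2\pi ijy/b},\qquad y=t-nx_0.
\]
\end{itemize}
\end{theorem}

By Poisson summation, $\Lambda_y(\alpha)=b\sum_jg(jb-y)>0$, where $g(x)=e^{(1-\alpha)x}/(1+e^x)$.

Condition \eqref{eq:dio} is mild. It holds if $\phi$ has atoms $x_1,x_2,x_3$ such that $(x_3-x_1)/(x_2-x_1)$ is irrational and not a Liouville number. Indeed, the bracket in \eqref{eq:dio} is at least $c\sum_{j=2,3}(1-\cos\xi(x_j-x_1))$, which is then bounded below by a power of $|\xi|$. When $\phi$ is a point mass, the asymptotics can be read off from \eqref{eq:real} below.

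\begin{corollary}[Exact Chernoff and Hoeffding asymptotics]\label{cor}
Let $\rho,\sigma$ be non-commuting, let $\phi$ be non-lattice, and let $0<\alpha<1$. Then
\begin{equation}\label{eq:hoeff}
\varepsilon_n(r(\alpha))\sim\frac{\alpha}{1-\alpha}\left(\frac{\pi(1-\alpha)}{\sin(\pi\alpha)\sqrt{2\pi n\eta''(\alpha)}}\right)^{1/\alpha}e^{-nI(\alpha)}.
\end{equation}
If $\alpha$ minimizes $Q$ on $(0,1)$, then
\begin{equation}\label{eq:chern}
P_n\sim\pi_0^\alpha\pi_1^{1-\alpha}\,\frac{\pi}{\sin\pi\alpha}\,\frac{(\tr\rho^\alpha\sigma^{1-\alpha})^n}{\sqrt{2\pi n\eta''(\alpha)}}.
\end{equation}
\end{corollary}

For commuting states the same formulas hold with $1/(\alpha(1-\alpha))$ in place of $\pi/\sin\pi\alpha$, by \cite{BR}. Our next result refines Theorem~\ref{thm:old2}.

\begin{theorem}[Third-order Stein's lemma]\label{thm:stein}
Under the assumptions of Theorem~\ref{thm:old2},
\[
-\log\beta_n(\varepsilon)=nD+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+\tfrac12\log n+O(1).
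\]
\end{theorem}

In the strong converse regime, non-commutativity changes the power of $n$. For commuting states, \cite{BR} and \eqref{eq:dual1} give the prefactor $n^{-1/(2\alpha)}$.

\begin{theorem}[Strong converse prefactor]\label{thm:sc}
Let $\rho,\sigma$ be non-commuting invertible states in finite dimensions. For every $\alpha>1$,
\[
1-\varepsilon_n(r(\alpha))\asymp n^{-1/2}e^{-nI(\alpha)}.
\]
\end{theorem}

Theorems~\ref{thm:stein} and \ref{thm:sc} determine the probabilities up to constant factors. We do not identify those constants.

\section{Mod-$\phi$ convergence and expansions of tail expectations}\label{sec:mod}

In this section $\phi$ is any nonzero finite measure on $\R$ whose transform $Q$ is finite on the strip $0<\re z<1$. The functions $\eta$ and $I$ are defined from $Q$ as before. We use the following variant of the definition in \cite{FMN,GZ}.

\begin{definition}
Finite measures $\mu_n$ on $\R$ converge mod-$\phi$ exponentially fast, with a limiting function $\psi$ analytic on the strip, if for each compact $\cK\subset(0,1)$ there are $C$ and $\theta\in(0,1)$ such that
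\begin{equation}\label{eq:mod}
\Big|\int e^{zx}\mu_n(dx)-\psi(z)Q(z)^n\Big|\le C(1+|z|^2)\,\theta^nQ(\re z)^n,\qquad\re z\in\cK.
\end{equation}
\end{definition}

In particular, $Q(z)^{-n}\int e^{zx}\mu_n(dx)\to\psi(z)$ exponentially fast on a complex neighbourhood of $\cK$. Since $n$ is an integer, $\phi$ need not be infinitely divisible. The next result plays the role of the expansions of tail expectations in \cite{GZ}. It is proved in Appendix~\ref{app:A}.

\begin{proposition}\label{prop:exp}
Assume \eqref{eq:mod}, and that $\phi$ is not a point mass. Put $\Lambda(z)=\psi(z)/(z(1-z))$, and suppose that $|\Lambda(\alpha+i\xi)|\le Ce^{-|\xi|}$, locally uniformly in $\alpha\in(0,1)$. Then conclusions (1) and (2) of Theorem~\ref{thm:main} hold for
\begin{equation}\label{eq:tail}
E_n(t)=\int\min(e^x,e^t)\,\mu_n(dx).
\end{equation}
With $G$ standard normal and $\zeta=iG/\sqrt{\eta''(\alpha)}$, the coefficients are
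\begin{equation}\label{eq:ck}
c_k=\mathbb E\Big[\text{coefficient of $\epsilon^{2k}$ in }\ \Lambda(\alpha+\epsilon\zeta)\exp\Big(\sum_{l\ge3}\frac{\eta^{(l)}(\alpha)}{l!}\zeta^l\epsilon^{l-2}\Big)\Big].
\end{equation}
\end{proposition}

For instance, with all functions evaluated at $\alpha$,
\[
c_1=-\frac{\Lambda''}{2\eta''}+\frac{\Lambda'\eta'''}{2(\eta'')^2}+\Lambda\Big(\frac{\eta^{(4)}}{8(\eta'')^2}-\frac{5(\eta''')^2}{24(\eta'')^3}\Big).
\]

\section{Mod-$\phi$ convergence for quantum tests and proofs of the main results}\label{sec:proofs}

\subsection{Mod-$\phi$ convergence of $(\mu_n)$}

The function $\gamma\mapsto\cE(\rho^{\otimes n},\gamma\sigma^{\otimes n})$ is concave, nondecreasing, and lies between $0$ and $\min(1,\gamma)$. Define $\mu_n((t,\infty))$ to be its right derivative at $\gamma=e^t$. Integrating the derivative shows that the optimal error $E_n$ has the form \eqref{eq:tail}. For commuting states $\mu_n=\phi^{*n}$. In general, the transform of $\mu_n$ is the R\'enyi-type quantity studied on the logarithmic scale by Hirche and Tomamichel \cite{HT}; see also \cite{LHC}.

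\begin{theorem}\label{thm:mod}
If $\rho$ and $\sigma$ do not commute, then $\mu_n$ converges mod-$\phi$ exponentially fast with limiting function
\[
\psi(z)=\frac{\pi z(1-z)}{\sin\pi z}.
\]
\end{theorem}

The proof, in Section~\ref{sec:key}, compares $\cE$ with a harmonic mean. If $A,B$ have nonzero eigenvalues $a_i,b_j$ with orthonormal eigenvectors $e_i,f_j$, let
\[
\cH(A,B)=\sum_{i,j}\frac{a_ib_j}{a_i+b_j}|\langle e_i,f_j\rangle|^2,\qquad
H_n(t)=\cH(\rho^{\otimes n},e^t\sigma^{\otimes n})=\int\frac{e^{x+t}}{e^x+e^t}\,\phi^{*n}(dx).
\]
At $\alpha=1$ and for $\alpha>1$, the following estimates replace Theorem~\ref{thm:mod}. They are proved in Appendix~\ref{app:B}.

\begin{proposition}\label{prop:clt}
In finite dimensions, if $\sigma>0$ and $\rho\sigma\ne\sigma\rho$, then $0\le E_n(t)-H_n(t)\le Cn^{-1/2}$ for all $t\in\R$.
\end{proposition}

\begin{proposition}\label{prop:sc}
Under the assumptions of Theorem~\ref{thm:sc}, let $t_n=n\eta'(\alpha)-\frac12\log n$. Then $1-E_n(t_n)\asymp n^{-1/2}e^{-nI(\alpha)}$.
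\end{proposition}

\subsection{Proofs of the results in Section~\ref{sec:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:mod} and Proposition~\ref{prop:exp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $|s|\le n^{1/4}$, define $\alpha_n$ by $n\eta'(\alpha_n)=n\eta'(\alpha)+s$. Then $\alpha_n\to\alpha$ and $nI(\alpha_n)=nI(\alpha)-(1-\alpha)s+O(s^2/n)$. So, uniformly in such $s$, Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:shift}
e^{nI(\alpha)}E_n(n\eta'(\alpha)+s)=d_ne^{(1-\alpha)s}(1+o(1)),\qquad d_n=\frac{\Lambda(\alpha)}{\sqrt{2\pi n\eta''(\alpha)}}.
\end{equation}
When $\eta'(\alpha)=0$, the choice $s=\log(\pi_1/\pi_0)$ proves \eqref{eq:chern}.

By \eqref{eq:dual1}, $e^{nI(\alpha)}\varepsilon_n(r(\alpha))$ is the supremum over $s$ of the left side of \eqref{eq:shift} minus $e^s$. That left side is at most $Ce^{(1-\alpha)s}$ for all $s$, by \eqref{eq:real} below and $ab/(a+b)\le a^\alpha b^{1-\alpha}$. Hence the range $|s|>n^{1/4}$ is negligible. Finally,
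\[
\sup_s\{de^{(1-\alpha)s}-e^s\}=\frac\alpha{1-\alpha}\big((1-\alpha)d\big)^{1/\alpha},
\]
and for $d\sim d_n$ the maximizer is $O(\log n)$. This proves \eqref{eq:hoeff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Let $S_n$ be a sum of $n$ independent variables with law $e^x\phi(dx)$. Then $H_n(t)=\mathbb P(S_n+U\le t)$, where $U$ is an independent logistic variable. For commuting states, $E_n(t)=\mathbb P(S_n-U'\le t)$ with $U'$ exponential. The Berry--Esseen theorem, together with Proposition~\ref{prop:clt} in the non-commuting case, gives
\[
\sup_t\Big|E_n(t)-\Phi\Big(\frac{t-nD}{\sqrt{nV}}\Big)\Big|\le Cn^{-1/2}.
\]
Put $t_*=nD+\sqrt{nV}\Phi^{-1}(\varepsilon)$. Then $E_n(t_*+s)-\varepsilon\le C(1+|s|)n^{-1/2}$ for all $s$. For a large constant $s_0$ and all large $n$, this difference is at least $n^{-1/2}$ at $s=s_0$ and is negative for $s\le-s_0$. So \eqref{eq:dual2} gives $\beta_n(\varepsilon)\asymp n^{-1/2}e^{-t_*}$.
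\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
By \eqref{eq:dual1}, $1-\varepsilon_n(r)=\inf_t\{(1-E_n(t))+e^{t-nr}\}$. The first term decreases in $t$ and the second increases. So the infimum lies between the minimum and the sum of the two terms at $t=t_n$. For $r=r(\alpha)$ the second term equals $n^{-1/2}e^{-nI(\alpha)}$, and the first has the same order by Proposition~\ref{prop:sc}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mod}}\label{sec:key}

The theorem follows from a trace inequality.

\begin{proposition}\label{prop:one}
There is an absolute constant $C$ such that, for all positive trace-class $A,B$ and all $0<\alpha<1$,
\[
0\le\cE(A,B)-\cH(A,B)\le C\sqrt{N_2N_4},\qquad N_p=\big\|A^{\alpha/p}B^{(1-\alpha)/p}\big\|_p^p.
\]
\end{proposition}

The numbers $N_p$ are finite by H\"older's inequality. The lower bound is known \cite{NS,JOPP}, and we recall its proof. For a projection $T$, Bessel's inequality gives
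\[
\tr A(1-T)+\tr BT\ge\sum_{i,j}\Big(a_i|\langle e_i,(1-T)f_j\rangle|^2+b_j|\langle e_i,Tf_j\rangle|^2\Big),
\]
and $a|x|^2+b|y|^2\ge\frac{ab}{a+b}|x+y|^2$. We prove the upper bound in the next two subsections.

\subsubsection{A determinant formula for the error}

Since $\int_0^\infty\log(1+x^2/y^2)\,dy=\pi|x|$, every self-adjoint trace-class $X$ satisfies
\[
\|X\|_1=\frac2\pi\int_0^\infty\log|\det(1+iX/y)|\,dy.
\]
This is a form of Coulson's integral \cite{Coulson}. We apply it to $A$, $B$ and $A-B$, and factor out the two separate contributions, as is done for Casimir energies in \cite{KK}:
\[
1+\frac{i(A-B)}y=\Big(1+\frac{iA}y\Big)(1-K_y)\Big(1-\frac{iB}y\Big),\qquad K_y=\frac{A}{y+iA}\cdot\frac{B}{y-iB}.
\]
The operator $K_y$ is trace class and $\|K_y\|<1$. By \eqref{eq:E} and multiplicativity of the determinant,
\begin{equation}\label{eq:det}
\cE(A,B)=-\frac1\pi\int_0^\infty\log|\det(1-K_y)|\,dy=\frac1\pi\int_0^\infty\sum_{m\ge1}\frac{\re\tr K_y^m}m\,dy.
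\end{equation}
The term $m=1$ equals $\cH(A,B)$. This follows from Tonelli's theorem and
\[
\frac1\pi\int_0^\infty\re\frac{ab}{(y+ia)(y-ib)}\,dy=\frac1\pi\int_0^\infty\frac{ab\,(y^2+ab)}{(y^2+a^2)(y^2+b^2)}\,dy=\frac{ab}{a+b}.
\]

For the other terms, put $F=A(y^2+A^2)^{-1/2}$, $G=B(y^2+B^2)^{-1/2}$ and $M_y=F^{1/2}G^{1/2}$. Then $K_y=F^{1/2}UF^{1/2}\,G^{1/2}U'G^{1/2}$, where $U$ and $U'$ are unitary functions of $A$ and $B$. H\"older's inequality gives
\[
|\tr K_y^m|=|\tr(UM_yU'M_y^*)^m|\le\sum_ks_k(M_y)^{2m}.
\]
With $\nu(x)=-\log(1-x)-x$, we conclude that
\begin{equation}\label{eq:rem}
\cE(A,B)-\cH(A,B)\le\frac1\pi\sum_k\int_0^\infty\nu\big(s_k(M_y)^2\big)\,dy.
\end{equation}

\subsubsection{Bounding the remainder}

Let $\ell_{k,p}=s_k(A^{\alpha/p}B^{(1-\alpha)/p})^p$ and $L_k=(\ell_{k,2}\ell_{k,4})^{1/2}$. By Cauchy--Schwarz, $\sum_kL_k\le\sqrt{N_2N_4}$. So it suffices to bound the $k$th integral in \eqref{eq:rem} by $CL_k$.

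We have $F\le\min(1,A/y)$ and $G\le\min(1,B/y)$. For $p=2,4$ this implies $F\le(A/y)^{2\alpha/p}$ and $G\le(B/y)^{2(1-\alpha)/p}$. Fact (F1) of Appendix~\ref{app:C} gives $s_k(M_y)^p\le\ell_{k,p}/y$. Multiplying the two bounds,
\begin{equation}\label{eq:large}
s_k(M_y)^3\le L_k/y.
\end{equation}
In particular we may assume $L_k>0$.

For small $y$ we must keep $s_k(M_y)$ away from $1$. Let $R=8L_k$, and let $P,P'$ be the spectral projections of $A,B$ for $(R,\infty)$. Since $P\le\min(1,A/R)$ and $P'\le\min(1,B/R)$, the proof of \eqref{eq:large} also gives $s_k(PP')\le1/2$. With $d=1-R/\sqrt{R^2+y^2}$, we claim that
\begin{equation}\label{eq:small}
s_k(M_y)^2\le1-d/25.
\end{equation}
Suppose not. Then there is a $k$-dimensional subspace whose unit vectors $v$ satisfy, with $x=G^{1/2}v$,
\[
\langle v,(1-G)v\rangle+\langle x,(1-F)x\rangle=1-\|M_yv\|^2\le d/25.
\]
Now $1-F\ge d(1-P)$ and $1-G\ge d(1-P')$. Hence $\|(1-P)x\|\le1/5$ and $\|(1-P')x\|\le\|(1-P')v\|\le1/5$. Also $1\ge\|x\|\ge\|M_yv\|>0.97$. It follows that
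\[
\|PP'x\|\ge\|x\|-2/5>0.57\,\|x\|
\]
on a $k$-dimensional space of vectors $x$. This contradicts $s_k(PP')\le1/2$ and proves \eqref{eq:small}.

By \eqref{eq:large} and \eqref{eq:small}, $s_k(M_y)^2\le w(y/L_k)$, where
\[
w(u)=\min\Big\{u^{-2/3},\ 1-\frac1{25}\Big(1-\frac8{\sqrt{64+u^2}}\Big)\Big\}.
\]
The function $\nu(w(u))$ is $O(\log(1/u))$ as $u\to0$ and $O(u^{-4/3})$ as $u\to\infty$, so it is integrable. As $\nu$ is increasing, the $k$th integral in \eqref{eq:rem} is at most $L_k\int_0^\infty\nu(w(u))\,du$. This proves Proposition~\ref{prop:one}.

\subsubsection{Convergence at exponential speed}

Let $Z_\alpha=\rho^{\alpha/2}\sigma^{(1-\alpha)/2}$. For the pair $(\rho,\sigma)$ we have $N_2=\|Z_\alpha\|_2^2=Q(\alpha)>0$ and $N_4=\tr Z_\alpha^2$. Since the states do not commute, $Z_\alpha\ne Z_\alpha^*$, and so
\[
\theta(\alpha)^2:=\frac{N_4}{N_2}=1-\frac{\|Z_\alpha-Z_\alpha^*\|_2^2}{2Q(\alpha)}<1.
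\]
Dominated convergence for the entries $\langle e_i,Z_\alpha f_j\rangle$ shows that $Z_\alpha$ is continuous in $\|\cdot\|_2$. Hence $\theta(\cdot)$ is continuous. Schatten norms are multiplicative under tensor products, so Proposition~\ref{prop:one} gives, for all $n$, $t$ and $0<\alpha<1$,
\begin{equation}\label{eq:real}
0\le E_n(t)-H_n(t)\le C\,\theta(\alpha)^n\,e^{(1-\alpha)t}Q(\alpha)^n.
\end{equation}
For $0<\re z<1$ we have
\begin{equation}\label{eq:mellin}
\int e^{(z-1)t}\min(e^x,e^t)\,dt=\frac{e^{zx}}{z(1-z)},\qquad
\int e^{(z-1)t}\frac{e^{x+t}}{e^x+e^t}\,dt=\frac{\pi e^{zx}}{\sin\pi z}.
\end{equation}
Therefore
\[
\int e^{zx}\mu_n(dx)-\psi(z)Q(z)^n=z(1-z)\int e^{(z-1)t}\big(E_n(t)-H_n(t)\big)\,dt.
\]
Let $\alpha=\re z\in\cK$. Apply \eqref{eq:real} with $\alpha+\epsilon$ for $t>0$ and with $\alpha-\epsilon$ for $t<0$. The last integral is then at most
\[
C\epsilon^{-1}\sum_\pm\big(\theta(\alpha\pm\epsilon)Q(\alpha\pm\epsilon)\big)^n
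\]
in modulus. For a small $\epsilon$ depending on $\cK$, continuity and compactness give \eqref{eq:mod}. This proves Theorem~\ref{thm:mod}.\qed

\section{Examples}\label{sec:ex}

The harmonic mean can be checked directly when $A$ is the projection onto a unit vector $v$. If $\cE=\cE(A,B)<1$, the only positive eigenvalue of $A-B$ is $1-\cE$, and it satisfies $\langle v,(B+1-\cE)^{-1}v\rangle=1$. Equivalently, $\cE=\langle v,B(B+1-\cE)^{-1}v\rangle$. Since $\cH=\langle v,B(B+1)^{-1}v\rangle$, we get $\cH\le\cE\le\cH/(1-\cE)$. So the relative difference is exponentially small whenever the error is, as \eqref{eq:real} predicts.

For two mixed qubit states, let $\rho=\operatorname{diag}(9/10,1/10)$, and let $\sigma$ have the same eigenvalues with eigenvectors $(1,\pm1)/\sqrt2$. Here $\phi$ is lattice with $x_0=0$ and $b=\log9$. The minimum of $Q$ is $Q(1/2)=4/5$, and $\eta''(1/2)=3b^2/8$. For equal priors, Theorem~\ref{thm:main}(2) gives
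\[
P_n=\frac{(4/5)^n}{\sqrt{3\pi n}}\Big(\sum_{j\in\Z}\frac1{3^j+3^{-j}}+O(1/n)\Big).
\]
The sum is about $1.4305$. For the Nussbaum--Szko\l a distributions it is replaced by $\sum_j3^{-|j|}=2$.

\appendix

\section{Proof of Proposition~\ref{prop:exp}}\label{app:A}

All estimates are uniform in $\alpha\in\cK$. Let $\chi(\xi)=Q(\alpha+i\xi)/Q(\alpha)$, the characteristic function of the tilted measure $e^{\alpha x}\phi(dx)/Q(\alpha)$. Put $u_n(t)=e^{(\alpha-1)t}Q(\alpha)^{-n}E_n(t)$. At $t=n\eta'(\alpha)$ this equals $e^{nI(\alpha)}E_n(t)$.

\emph{Smoothing.} By \eqref{eq:mod} and \eqref{eq:mellin},
\[
\int e^{i\xi t}u_n(t)\,dt=\Lambda(\alpha+i\xi)\chi(\xi)^n+O(\theta^n),\qquad\text{uniformly in }\xi\in\R.
\]
From \eqref{eq:tail} we have $0\le E_n'\le E_n$, so $|u_n'|\le u_n$ almost everywhere. Thus $\sup u_n\le\int u_n\le C$, and $u_n$ is Lipschitz uniformly in $n$. Convolving $u_n$ with a Gaussian of standard deviation $h$ changes it by $O(h)$. In the Fourier inversion of the convolution, the term $O(\theta^n)$ contributes $O(\theta^n/h)$, and dropping the factor $e^{-h^2\xi^2/2}$ from the main term costs $O(h^2)$. With $h=\theta^{n/2}$ we obtain
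\begin{equation}\label{eq:inv}
u_n(t)=\frac1{2\pi}\int e^{-i\xi t}\Lambda(\alpha+i\xi)\chi(\xi)^n\,d\xi+O(\theta^{n/2}).
\end{equation}

\emph{The central part.} Take $t=n\eta'(\alpha)$, and $\delta$ so small that $0<|\chi(\xi)|\le e^{-c\xi^2}$ for $|\xi|\le\delta$. On this interval substitute $\xi=x/\sqrt{n\eta''(\alpha)}$. The integrand becomes $e^{-x^2/2}$ times the function in \eqref{eq:ck}, with $G=x$ and $\epsilon=n^{-1/2}$.

The range $|x|>n^{1/7}$ contributes less than any power of $n$. On $|x|\le n^{1/7}$ the exponent in \eqref{eq:ck} is bounded, so Taylor's formula to order $2m+1$ in $\epsilon$ has remainder at most $\epsilon^{2m+2}$ times a polynomial in $|x|$. The odd powers of $\epsilon$ carry odd polynomials in $x$, which integrate to zero. Hence $|\xi|\le\delta$ contributes
\[
(2\pi n\eta''(\alpha))^{-1/2}\Big(\sum_{k\le m}c_kn^{-k}+O(n^{-m-1})\Big).
\]

\emph{The non-lattice case.} For fixed $T$, the range $\delta\le|\xi|\le T$ is exponentially small, since $|\chi|<1$ there. Let $\Delta(\xi)=(1-|\xi|/\delta)_+$, whose Fourier transform is nonnegative. Since $|\chi|^{2l}$ is a characteristic function, for every real $a$ we have
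\[
\int|\chi(\xi)|^{2l}\Delta(\xi-a)\,d\xi\le\int|\chi(\xi)|^{2l}\Delta(\xi)\,d\xi\le Cl^{-1/2}.
\]
So $|\xi|>T$ contributes at most $Ce^{-T}n^{-1/2}$. Letting $n\to\infty$ and then $T\to\infty$ proves $\mathcal C_n(\alpha)\to\Lambda(\alpha)$.

Under \eqref{eq:dio}, fix $N$ and take $\epsilon=1/(2N)$ there. Then $|\chi|^n\le e^{-c\sqrt n}$ on $\delta\le|\xi|\le N\log n$, while $|\xi|>N\log n$ contributes $O(n^{-N})$. This proves \eqref{eq:series}.

\emph{The lattice case.} Here $\chi(\xi+2\pi/b)=e^{2\pi ix_0/b}\chi(\xi)$. So the integral in \eqref{eq:inv} equals the same integral over $|\xi|\le\pi/b$ with $\Lambda_y$ in place of $\Lambda$. The derivatives of $\Lambda_y$ are bounded uniformly in $y$, and $|\chi|<1$ for $0<|\xi|\le\pi/b$. The computation of the central part now gives (2).\qed

\section{Proofs of Propositions~\ref{prop:clt} and \ref{prop:sc}}\label{app:B}

In this appendix the dimension is finite and $\sigma>0$. We use three tools.

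The first is the Birman--Schwinger principle. Let $\kappa_k=\lambda_k((A-B)_+)$. For $\kappa>0$, Sylvester's law of inertia applied to $A-(B+\kappa)$ gives
\begin{equation}\label{eq:BS}
\kappa_k>\kappa\iff\lambda_k\big(A^{1/2}(B+\kappa)^{-1}A^{1/2}\big)>1.
\end{equation}

The second is a smoothing kernel. For a small $\delta>0$, independent of $n$, let $J$ be the convolution of $(\sin(\delta x/4)/x)^4$ with $(1+|x|)^{-4}$. Then, with $\hat J$ bounded,
\begin{equation}\label{eq:J}
c(1+|x|)^{-4}\le J(x)\le C(1+|x|)^{-4},\qquad J(x)=\int_{-\delta}^\delta\hat J(\xi)e^{i\xi x}\,d\xi.
\end{equation}

The third is the decay of an operator-valued characteristic function.

\begin{lemma}\label{lem:decay}
Let $\tau$ be a state that does not commute with $\sigma$, and let $p\ge1$. For small $|\xi|$,
\[
\|\tau^{1/(2p)}\sigma^{i\xi}\tau^{1/(2p)}\|_p\le e^{-c\xi^2}.
\]
\end{lemma}

\begin{proof}
Let $\tau_\xi=\sigma^{i\xi}\tau\sigma^{-i\xi}$. By (F2) and (F3), the $p$th power of the norm is
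\[
\|\tau^{1/(2p)}\tau_\xi^{1/(2p)}\|_p^p\le\|\tau^{1/2}\tau_\xi^{1/2}\|_1\le\big(1-\tfrac14\|\tau-\tau_\xi\|_1^2\big)^{1/2}.
\]
Finally $\|\tau-\tau_\xi\|_1=|\xi|\,\|[\log\sigma,\tau]\|_1+O(\xi^2)$, and the commutator is nonzero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:clt}}

The lower bound is part of Proposition~\ref{prop:one}. For the upper bound, split $(\mathbb C^d)^{\otimes n}$ into an orthogonal sum of irreducible $GL(d)$-modules, which we call blocks. Both $\rho^{\otimes n}$ and $e^t\sigma^{\otimes n}$ preserve each block, and $\cE$ and $\cH$ are additive over blocks. Let $A,B$ be their restrictions to one block. We may assume that $a=\|A\|>0$. All constants below are independent of the block and of $t$.

\emph{Step 1: the mass of $A$ is near the top of its spectrum.} We claim that
\begin{equation}\label{eq:top}
a^{1/2}\tr A^{1/2}\le C\tr A.
\end{equation}
Write $\rho=\operatorname{diag}(p_1,\dots,p_d)$ with $p_1\ge\dots\ge p_d\ge0$. On a vector of weight $(m_1,\dots,m_d)$, $A$ acts as $\prod_i p_i^{m_i}$. Let $\mathcal V_0$ be generated from the highest weight vector by the lowering operators $\mathsf E_{ji}$, $i<j$, with $p_i=p_j$. Then $A$ is a scalar on $\mathcal V_0$. By the Poincar\'e--Birkhoff--Witt theorem, the block is spanned by ordered monomials in the $\mathsf E_{ji}$ with $p_i>p_j$, applied to $\mathcal V_0$. Each such factor multiplies the eigenvalue of $A$ by $p_j/p_i<1$. Hence $A=a$ on $\mathcal V_0$, and
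\[
\tr A^{1/2}\le a^{1/2}\dim\mathcal V_0\prod_{p_i>p_j}\big(1-\sqrt{p_j/p_i}\big)^{-1}.
\]
Since $\tr A\ge a\dim\mathcal V_0$, this proves \eqref{eq:top}.

\emph{Step 2: an integral bound.} Let $f(x)=1/(1+e^{-x})$ and
\[
W(u)=A^{1/2}f(u-\log B)A^{1/2}=e^uA^{1/2}(B+e^u)^{-1}A^{1/2}.
\]
Then $0\le W(u)\le A$, and $W(u)\to0$ as $u\to-\infty$. By \eqref{eq:BS}, $\lambda_k(W(u))\le e^u$ exactly when $\kappa_k\le e^u$. By continuity, $\lambda_k(W(\log\kappa_k))=\kappa_k$, with the limiting interpretation if $\kappa_k=0$. Also $\kappa_k\le a$, and
\[
\tr A-\cH(A,B)=\sum_{i,j}\frac{a_i^2}{a_i+b_j}|\langle e_i,f_j\rangle|^2\le\tr W(\log a).
\]
Let $\Pi_u$ be the spectral projection of $W(u)$ for $[0,e^u]$. We obtain
\begin{equation}\label{eq:flow}
\cE(A,B)-\cH(A,B)\le\sum_k\big[\lambda_k(W(\log a))-\lambda_k(W(\log\kappa_k))\big]=\int_{-\infty}^{\log a}\tr\Pi_uW'(u)\,du.
\end{equation}
For the equality, note that the eigenvalues are Lipschitz in $u$. For almost every $u$, the derivatives of those belonging to one eigenspace add up to the trace of $W'(u)$ on that eigenspace.

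\emph{Step 3: smoothing.} Fix $u=\log a-s$ with $s\ge0$. By \eqref{eq:top},
\begin{equation}\label{eq:mass}
\tr\Pi_uW(u)\le\sum_k\min(\lambda_k(A),e^u)\le e^{u/2}\tr A^{1/2}\le Ce^{-s/2}\tr A.
\end{equation}
Since $f'\le f$, the same bound holds for $\tr\Pi_uW'(u)$. The traces $\tr A$ add up to $1$ over the blocks. So the range $s>\log n$ in \eqref{eq:flow} contributes $O(n^{-1/2})$ in total.

For $s\le\log n$, define
\[
\Psi(x)=\tr\Pi_uA^{1/2}J(u-x-\log B)A^{1/2}\ge0,\qquad M_j=\int_{-\delta}^\delta|\xi|^j\|A^{1/2}B^{i\xi}A^{1/2}\|_1\,d\xi.
\]
By \eqref{eq:J} we have $\tr\Pi_uW'(u)\le C\Psi(0)$, $\Psi\le CM_0$ and $|\Psi'|\le CM_1$. Moreover, for all real $y$,
\[
\int_0^\infty J(y-x)\,dx\le Cf(y)+C(1+|y|)^{-3}\le Cf(y)+C\int_\R\frac{J(y-x)}{(1+|x|)^3}\,dx.
\]
Putting $y=u-\log B$ and using \eqref{eq:mass}, we get $\int_0^\infty\Psi\le Ce^{-s/2}\tr A+CM_0$. Comparing $\Psi(0)$ with its average over $[0,\ell]$ gives, for any $\ell>0$,
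\[
\tr\Pi_uW'(u)\le C\Big(\frac{e^{-s/2}\tr A+M_0}\ell+\ell M_1\Big).
\]

Now sum over the blocks, with $s$ and $\ell$ fixed. The trace norm is additive over blocks and multiplicative over tensor factors, so Lemma~\ref{lem:decay} gives
\[
\sum_{\text{blocks}}M_j=\int_{-\delta}^\delta|\xi|^j\|\rho^{1/2}\sigma^{i\xi}\rho^{1/2}\|_1^n\,d\xi\le Cn^{-(j+1)/2}.
\]
Take $\ell=\sqrt n\,e^{-s/4}$. As $n^{-1/2}\le e^{-s/2}$, the sum of the integrands is at most $Ce^{-s/4}n^{-1/2}$. Integrating over $s$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:sc}}

Let $A=\rho^{\otimes n}$ and $B=e^{t_n}\sigma^{\otimes n}$, so that $1-E_n(t_n)=\sum_k\kappa_k$. Put $s=1-1/\alpha$ and $\omega=\sigma^{-s/2}\rho\sigma^{-s/2}$. The tilted state $\tau=e^{-\eta(\alpha)}\omega^\alpha$ is invertible and does not commute with $\sigma$. Differentiation gives $\eta'(\alpha)=\tr\tau\log\omega-\alpha^{-1}\tr\tau\log\sigma$, that is,
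\begin{equation}\label{eq:r}
r(\alpha)=\tr\tau\log\tau-\tr\tau\log\sigma.
\end{equation}
Define $\Gamma=\tau^{\otimes n}$, $Z=e^{n\eta(\alpha)-(\alpha-1)t_n}$, $g(x)=e^{sx}/(1+e^x)$, and
\[
\widetilde W(u)=\Gamma^{1/(2\alpha)}g(\log B-u)\,\Gamma^{1/(2\alpha)}.
\]
We have $(B+e^u)^{-1}=e^{-u/\alpha}B^{-s}g(\log B-u)$ and $B^{-s/2}AB^{-s/2}=(Z\Gamma)^{1/\alpha}$. Since $XX^*$ and $X^*X$ have the same eigenvalues, \eqref{eq:BS} becomes
\begin{equation}\label{eq:BS2}
\kappa_k>e^u\iff Z\,\lambda_k(\widetilde W(u))^\alpha>e^u.
\end{equation}
As $Zn^{-\alpha/2}=n^{-1/2}e^{-nI(\alpha)}$, we must show that $\sum_k\kappa_k\asymp Zn^{-\alpha/2}$.

\subsubsection{The upper bound}

Let $M_\xi=(\tau^{1/(2\alpha)}\sigma^{i\xi}\tau^{1/(2\alpha)})^{\otimes n}$. We use \eqref{eq:BS2}, then $g\le CJ$ and the triangle inequality for the Ky Fan norm $\sum_{j\le k}s_j$:
\[
(\kappa_k/Z)^{1/\alpha}\le\sup_u\lambda_k(\widetilde W(u))\le C\int_{-\delta}^\delta\frac1k\sum_{j\le k}s_j(M_\xi)\,d\xi.
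\]
Take the $\ell^\alpha$ norm in $k$. Minkowski's inequality, (F4) and Lemma~\ref{lem:decay} give
\[
\Big(\sum_k\kappa_k/Z\Big)^{1/\alpha}\le C\int_{-\delta}^\delta\|M_\xi\|_\alpha\,d\xi\le Cn^{-1/2}.
\]

\subsubsection{The lower bound}

Put $X=\log\Gamma-n\tr\tau\log\tau$, $Y=\log\sigma^{\otimes n}-n\tr\tau\log\sigma$, and $\gamma_x=\exp(n\tr\tau\log\tau+x)$.

\begin{lemma}\label{lem:window}
There is a constant $b$ such that, for large $n$ and all $|x|,|y|\le2\sqrt n$, the spectral projections $P=1_{\{|X-x|\le b\}}$ and $P'=1_{\{|Y-y|\le b\}}$ satisfy
\[
\gamma_x\tr P\le Cn^{-1/2},\qquad\gamma_x\tr PP'\ge cn^{-1},\qquad\gamma_x\tr(PP')^2\le Cn^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ have eigenvalues $\tau_i$ and eigenvectors $v_i$. Give $(\log\tau_i,\log q_j)$ probability $\tau_i|\langle v_i,f_j\rangle|^2$, and let $S_n\in\R^2$ be the centred sum of $n$ independent copies. Its covariance is nonsingular. Otherwise a nontrivial linear combination of $\log\tau$ and $\log\sigma$ would be scalar, and $\tau$ would commute with $\sigma$.

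On the range of $P$, $\Gamma$ is within a factor $e^b$ of $\gamma_x$. So the first two quantities are comparable with
\[
\mathbb P(|S_{n,1}-x|\le b)\qquad\text{and}\qquad\mathbb P(|S_{n,1}-x|\le b,\ |S_{n,2}-y|\le b).
\]
The first is at most $C\,\mathbb EJ(S_{n,1}-x)\le Cn^{-1/2}$, by \eqref{eq:J}.

For the second, let $h(w)=(b^2-|w|^2)J(w_1)J(w_2)$, with $b$ so large that $\int h>0$. This function is integrable, bounded, and negative for $|w|>b$, and its Fourier transform is supported in $[-\delta,\delta]^2$. For small $\delta$, Fourier inversion and dominated convergence give
\[
n\,\mathbb Eh(S_n-w)-\varphi(w/\sqrt n)\int h\to0\qquad\text{uniformly in }w\in\R^2,
\]
where $\varphi$ is the limiting Gaussian density of $S_n/\sqrt n$. This proves the second bound.

For the third, note that $P\le C\gamma_x^{-1/2}\Gamma^{1/2}J(X-x)$ and $P'\le CJ(Y-y)$. By (F1) and \eqref{eq:J},
\[
\gamma_x\tr(PP')^2\le C\int_{[-\delta,\delta]^4}|\Theta|^n\,da\,da'\,d\xi\,d\xi',\qquad\Theta=\tr\tau^{1/2+ia}\sigma^{i\xi}\tau^{1/2+ia'}\sigma^{i\xi'}.
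\]
Let $\zeta=a+a'$. By Cauchy--Schwarz $|\Theta|\le1$, and $\Theta=1$ on the line $\zeta=\xi=\xi'=0$. So $\log|\Theta|$ and its gradient vanish on this line.

Let $X_1,Y_1$ denote $X,Y$ for $n=1$. Expanding to second order at the origin, the Hessian form of $-\log|\Theta|$ in $(\zeta,\xi,\xi')$ is
\[
\big\|\tau^{1/4}\big(\zeta X_1+(\xi+\xi')Y_1\big)\tau^{1/4}\big\|_2^2+\tfrac12(\xi^2+\xi'^2)\,\big\|[\tau^{1/2},Y_1]\big\|_2^2.
\]
It is positive definite, since $X_1\ne0$ and the commutator is nonzero. By continuity it remains so near the origin. Hence $|\Theta|\le e^{-c(\zeta^2+\xi^2+\xi'^2)}$ on $[-\delta,\delta]^4$ for small $\delta$, and the integral is $O(n^{-3/2})$.
\end{proof}

The operator $P'PP'$ has rank at most $\tr P$. By the first two bounds of Lemma~\ref{lem:window}, for small $c_1$ its eigenvalues below $c_1n^{-1/2}$ carry at most half of its trace. By Cauchy--Schwarz and the third bound, at least $c_2\gamma_x^{-1}n^{-1/2}$ of its eigenvalues are at least $c_1n^{-1/2}$.

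Let $|y|\le\sqrt n$ and $u=t_n+n\tr\tau\log\sigma+y$. Then $\log B-u=Y-y$, and \eqref{eq:r} gives $e^u=Zn^{-\alpha/2}\gamma_y$. Since $g(Y-y)\ge cP'$ and $\Gamma^{1/\alpha}\ge c\gamma_x^{1/\alpha}P$, (F1) yields
\[
\lambda_k(\widetilde W(u))\ge c_3\gamma_x^{1/\alpha}\lambda_k(P'PP').
\]
Take $x=y+x_*$, where the constant $x_*$ satisfies $(c_1c_3)^\alpha e^{x_*}>1$. By \eqref{eq:BS2}, at least $c_2\gamma_x^{-1}n^{-1/2}$ of the $\kappa_k$ exceed $e^u$. Therefore
\[
\sum_k\kappa_k=\int e^u\,\#\{k:\kappa_k>e^u\}\,du\ge\int_{-\sqrt n}^{\sqrt n}Zn^{-\alpha/2}\,c_2e^{-x_*}n^{-1/2}\,dy=2c_2e^{-x_*}Zn^{-\alpha/2}.
\]
This proves Proposition~\ref{prop:sc}.\qed

\section{Standard inequalities}\label{app:C}

Besides H\"older's inequality for Schatten norms and the basic properties of Fredholm determinants \cite{Simon}, we used the following.
\begin{itemize}
\item[(F1)] If $0\le F\le F'$ and $0\le G\le G'$, then $s_k(F^{1/2}G^{1/2})\le s_k(F'^{1/2}G'^{1/2})$ for all $k$. This is the min-max principle, applied twice.
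\item[(F2)] (Araki \cite{Araki}.) For positive matrices $X,Y$ and $p\ge1$, $\|X^{1/p}Y^{1/p}\|_p^p\le\|XY\|_1$.
\item[(F3)] (Fuchs and van de Graaf \cite{FvG}.) For states $\tau,\tau'$, $\|\tau^{1/2}\tau'^{1/2}\|_1^2\le1-\frac14\|\tau-\tau'\|_1^2$.
\item[(F4)] (Hardy.) For $p>1$ and $x_j\ge0$, $\sum_k\big(k^{-1}\sum_{j\le k}x_j\big)^p\le\big(\frac p{p-1}\big)^p\sum_kx_k^p$.
\end{itemize}

\end{document}
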